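\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\e}{{\mathbf e}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\title{\bf Exceptional moduli for quantum cat maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\renewcommand{\thefootnote}{}
\footnotetext{\textbf{Mathematics Subject Classification:} 81Q50, 11L07, 11B39, 11N25.}
\footnotetext{\textbf{Key Words:} cat maps, quantum unique ergodicity, scars, Lucas sequences.}}

\begin{abstract}
Let $U_N$ be the $N$-dimensional quantization of a hyperbolic automorphism
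of the two-torus. All of its eigenfunctions are known to equidistribute as
$N\to\infty$ outside a set of density zero. It is shown that this
exceptional set can be taken to have at most $x^{1/2+o(1)}$ elements up to
$x$. The proof uses no information about the order of the automorphism
modulo $N$. A lower bound for the size of the exceptional set and a result
for moduli in polynomial sequences are included.
\end{abstract}

\section{Motivation}

A {\em cat map} is a matrix $A\in{\rm SL}_2(\Z)$ with $|\tr A|>2$, acting on
the torus $\T^2=\R^2/\Z^2$. We make the usual assumption that each row of
$A$ contains an even entry; an example is
$\left(\begin{smallmatrix}2&3\\1&2\end{smallmatrix}\right)$. The quantization
of $A$, due to Hannay and Berry \cite{HB}, depends on a positive integer $N$,
which we call the {\em modulus}. We follow the conventions of \cite{KR2}. Put
$\e(z)=\exp(2\pi iz)$. For a row vector $n=(n_1,n_2)\in\Z^2$ and a function
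$f\in C^\infty(\T^2)$, define operators on $L^2(\Z/N\Z)$ by
\[
T_N(n)\psi(q)=\e\left(\frac{n_1n_2}{2N}+\frac{n_2q}{N}\right)\psi(q+n_1),
\qquad
\Op_N(f)=\sum_{n\in\Z^2}\widehat f(n)T_N(n).
\]
The operators $T_N(n)$ are unitary, and with $\omega(m,n)=m_1n_2-m_2n_1$
they satisfy
\begin{equation}\label{eq:weyl}
T_N(m)T_N(n)=\e\left(\frac{\omega(m,n)}{2N}\right)T_N(m+n).
\end{equation}
The {\em quantum cat map} is a unitary operator $U_N$, unique up to a scalar,
for which
\begin{equation}\label{eq:egorov}
U_N^{-1}T_N(n)U_N=T_N(nA)\qquad\text{for all }n\in\Z^2.
\end{equation}
A unit vector $\psi$ is a {\em $w$-quasimode} if $\|U_N\psi-\zeta\psi\|\le w$
for some $\zeta$ with $|\zeta|=1$. Thus, the $0$-quasimodes are the
normalized eigenfunctions. We let
\[
\Delta_N(f,w)=\max_\psi\left|\langle\Op_N(f)\psi,\psi\rangle-\int_{\T^2}f\right|,
\qquad \Delta_N(f)=\Delta_N(f,0),
\]
the maximum being over all $w$-quasimodes. A set $\cE$ of moduli is an
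{\em exceptional set} if quantum unique ergodicity holds outside it, that is,
if $\Delta_N(f)\to0$ for every $f$ as $N\to\infty$ with $N\notin\cE$.

There is a large literature on the eigenfunctions of $U_N$ (see, among others,
Bhakta and Shparlinski \cite{BS}, Bourgain \cite{Bo}, Bouzouina and De
Bi\`evre \cite{BD}, Degli Esposti, Graffi and Isola \cite{DGI}, Kurlberg,
Ostafe, Rudnick and Shparlinski \cite{KORS}, and Kurlberg and Rudnick
\cite{KR1,KR2}). By \cite{KR2}, there is an exceptional set of density zero.
By the work of Faure, Nonnenmacher and De Bi\`evre \cite{FND} on scarred
eigenfunctions, there is no finite one. Bourgain \cite{Bo} proved that
$\Delta_N(f)\ll N^{-\delta}$ for some $\delta>0$ and almost all $N$, and
Ostafe, Shparlinski and Voloch \cite{OSV} obtained explicit exponents.

It remains to ask how thin an exceptional set can be. The results for almost
all $N$ rest on lower bounds for the order of $A$ modulo $N$ or modulo its
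prime factors, and the moduli of small order were singled out in \cite{KR2}
as a fundamental problem. Primes cause little trouble: Bourgain \cite{Bo}
handles those $p$ for which the order exceeds $p^{\varepsilon}$, and this
leaves $O(x^{2\varepsilon})$ primes up to $x$. Composite moduli of small order
should be far more plentiful. A construction of Erd\H os \cite{Er}, together
with the usual conjecture on smooth shifted primes, gives $x^{1-o(1)}$ moduli
$N\le x$ for which the order is $N^{o(1)}$. As far as we know, it has not been
shown before that there is an exceptional set with $O(x^{1-c})$ elements up to
$x$, for any $c>0$.

Our main result, Theorem~\ref{thm:main}, provides an exceptional set $\cE$
with
\[
\#\{N\le x:N\in\cE\}\le x^{1/2+o(1)},
\]
and it applies to $o(1/\log N)$-quasimodes as well. The proof takes up
Sections~\ref{sec:3}--\ref{sec:5}. It follows the dynamics only for a large
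multiple of $\log N$ steps, so the order of $A$ plays no part. In
Section~\ref{sec:2} we show that the counting function of every exceptional
set grows faster than any power of $\log x$. We expect that $x^{1/2+o(1)}$ can
be replaced by $x^{o(1)}$, but we do not prove this. As some evidence, we show
in Section~\ref{sec:6} that quantum unique ergodicity holds along almost all
terms of any polynomial sequence, such as the squares.

The matrix $A$ is fixed from now on. Constants in $O$, $\ll$, $\gg$ and
$\asymp$, as well as the meaning of ``large'', may depend on $A$ and on any
other object declared to be fixed. For a set $\cE$ of moduli, $\cE(x)$ denotes
the set of its elements not exceeding $x$. Logarithms are natural, $\tau(m)$ is
the number of positive divisors of $m$, and $|n|$ is the Euclidean length
of~$n$.

\section{Easy proof for the existence of many exceptional moduli}
\label{sec:2}

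Let $\lambda$ be the larger of the absolute values of the eigenvalues of $A$,
so that $\lambda>2$. Much of the paper concerns the recurrence
\begin{equation}\label{eq:rec}
y_{j+1}+y_{j-1}=(\tr A)\,y_j,\qquad j\in\Z.
\end{equation}
Let $(u_j)$ and $(v_j)$ be its solutions with $u_0=0$, $u_1=1$ and $v_0=2$,
$v_1=\tr A$. Then $u_{-j}=-u_j$ and $v_{-j}=v_j$, the Cayley--Hamilton theorem
gives
\begin{equation}\label{eq:power}
A^j=u_jA-u_{j-1}I,
\end{equation}
and for $j\ge0$ we have
\begin{equation}\label{eq:size}
|u_j|=\frac{\lambda^j-\lambda^{-j}}{\lambda-\lambda^{-1}}\le\lambda^j,
\qquad |v_j|=\lambda^j+\lambda^{-j}.
\end{equation}

The mechanism behind the next result, a localized state averaged over a short
period, is that of \cite{FND}. We only observe that it works for all large
divisors of $u_m$.

\begin{thm}\label{thm:lower}
Every exceptional set $\cE$ satisfies
\[
\#\cE(x)\ge\exp\left((\log x)^{(\log2+o(1))/\log\log\log x}\right)
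\qquad\text{as }x\to\infty.
\]
\end{thm}

\begin{proof}
Let $f(\theta_1,\theta_2)=\frac1{250}\bigl|\sum_{r=1}^{250}\e(r\theta_2)\bigr|^2$.
The mean of $f$ is $1$, and its Fourier coefficients add up to $250$. The
operator $\Op_N(f)$ is multiplication by a nonnegative function. We claim that
$\Delta_N(f)\ge1$ whenever $m$ is large, $N\mid u_m$ and $N\ge|u_m|^{1/2}$.

By \eqref{eq:power}, the matrix $A^m$ is scalar modulo $N$. As its determinant
is $1$, we get $A^{2m}\equiv I\pmod N$. It follows that
$A^{12m}\equiv I\pmod{2N}$, by squaring if $N$ is even, and from
$A^6\equiv I\pmod2$ if $N$ is odd. Since $T_N(n)$ depends only on $n$ modulo
$2N$, the Hermitian operator
\[
D=\frac1{12m}\sum_{j=0}^{12m-1}U_N^{-j}\Op_N(f)U_N^{j}
\]
commutes with $U_N$. Hence, its top eigenspace contains a normalized
eigenfunction $\psi$ of $U_N$, and
$\langle\Op_N(f)\psi,\psi\rangle=\langle D\psi,\psi\rangle\ge\langle D\varphi,\varphi\rangle$
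for every unit vector $\varphi$.

Take for $\varphi$ the normalized indicator function of
$\{1,\dots,\lfloor\sqrt N\rfloor\}$. The definition of $T_N(n)$ shows that
$\langle T_N(n)\varphi,\varphi\rangle=1+O(N^{-1/4})$ for $|n|\le N^{1/4}$. If
$0\le j\le m/9$, then every frequency $n$ of $f$ has
$|nA^j|\ll\lambda^{m/9}$, whereas $N^{1/4}\gg\lambda^{m/8}$. By
\eqref{eq:egorov}, the $j$th summand of $D$ therefore has expectation
$250+o(1)$ in $\varphi$ for these $j$. The other summands have nonnegative
expectation. So $\langle D\varphi,\varphi\rangle\ge250/108+o(1)>2$, which
proves the claim.

At least half of the divisors of $u_m$ are at least $|u_m|^{1/2}$. By
Carmichael's theorem \cite{Ca}, each $u_d$ with $d>12$ has a prime factor which
divides none of $u_1,\dots,u_{d-1}$. Since $u_d\mid u_m$ when $d\mid m$, we
obtain $\tau(|u_m|)\ge2^{\tau(m)-12}$. All but finitely many $N$ with
$\Delta_N(f)\ge1$ belong to $\cE$, so $\#\cE(x)\ge2^{\tau(m)-13}-O(1)$ for
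every $m\le\log x/\log\lambda$. To finish, we use that the maximum of $\tau(m)$
over $m\le z$ is $z^{(\log2+o(1))/\log\log z}$ (see \cite[Chapter I.5]{Te}).
\end{proof}

\section{Elementary bounds for the matrix elements}
\label{sec:3}

For a positive integer $t$ and a nonzero $n\in\Z^2$, we set
\[
M_N(n,t)=\max_{\|\psi\|=1}\ \frac1t\sum_{j=0}^{t-1}
\left|\langle T_N(nA^{2j})\psi,\psi\rangle\right|.
\]
If $\psi$ is a $w$-quasimode, then $\|U_N^{j}\psi-\zeta^{j}\psi\|\le jw$ for
$j\ge0$. By \eqref{eq:egorov}, the number
$\langle T_N(nA^{j})\psi,\psi\rangle=\langle T_N(n)U_N^j\psi,U_N^j\psi\rangle$
is within $2jw$ of $\langle T_N(n)\psi,\psi\rangle$. Consequently,
\begin{equation}\label{eq:quasi}
|\langle T_N(n)\psi,\psi\rangle|\le M_N(n,t)+2tw.
\end{equation}

We put $Q(n)=\omega(n,nA)$. Since $A$ has no rational eigenvector,
$1\le|Q(n)|\ll|n|^2$. Let $\cS_N$ be the group of all solutions $y=(y_j)$ of
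\eqref{eq:rec} in $\Z/N\Z$. A solution is determined by any two consecutive
terms, so $\#\cS_N=N^2$. For $y\in\cS_N$, let
\[
F(y)=\frac1t\sum_{j=0}^{t-1}\e(y_{2j}/N).
\]
Our first lemma is the trace inequality of Kurlberg and Rudnick \cite{KR2},
for moments of any order as in \cite{Bo,KORS}, but with an average which need
not run over a full period.

\begin{lem}\label{lem:trace}
For every positive integer $\ell$, we have
\[
M_N(n,t)^{2\ell}\le\frac{|Q(n)|}{N}\sum_{y\in\cS_N}|F(y)|^{2\ell}.
\]
\end{lem}

\begin{proof}
Let $\psi$ attain the maximum in the definition of $M_N(n,t)$. For suitable
complex numbers $\zeta_j$ of absolute value one, the Hermitian operator
\[
D=\frac1{2t}\sum_{j=0}^{t-1}
\left(\zeta_jT_N(nA^{2j})+\overline{\zeta_j}\,T_N(-nA^{2j})\right)
\]
has $\langle D\psi,\psi\rangle=M_N(n,t)$. Hence,
$M_N(n,t)^{2\ell}\le\tr D^{2\ell}$. The trace of $T_N(m)$ has absolute value
$N$ if $m\equiv0\pmod N$, and it vanishes otherwise. Expanding $D^{2\ell}$ by
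means of \eqref{eq:weyl}, we find that $\tr D^{2\ell}\le N\nu/(2t)^{2\ell}$,
where $\nu$ counts the choices of signs and of $0\le j_1,\dots,j_{2\ell}<t$
with
\[
\pm nA^{2j_1}\pm\cdots\pm nA^{2j_{2\ell}}\equiv0\pmod N.
\]
To a column vector $z\in(\Z/N\Z)^2$ we attach the sequence
$y(z)=(nA^jz)_{j\in\Z}$, which lies in $\cS_N$. By the orthogonality of
characters,
\[
\frac{\nu}{(2t)^{2\ell}}=\frac1{N^2}\sum_{z}\bigl({\rm Re}\,F(y(z))\bigr)^{2\ell}.
\]
The kernel of the homomorphism $z\mapsto y(z)$ is the kernel modulo $N$ of the
integer matrix with rows $n$ and $nA$. This matrix has determinant $Q(n)$, so
its Smith normal form shows that the kernel has at most $|Q(n)|$ elements. The
lemma follows.
\end{proof}

We therefore need to know that $F(y)$ is small for all but somewhat fewer than
$N$ of the $N^2$ sequences $y$. The symmetry $j\mapsto-j$ of \eqref{eq:rec}
turns this into a question about a single residue modulo $N$. For $0\le m<t$
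and $\theta\in\R$, let
\[
G_m(\theta)=\frac1t\sum_{j=0}^{m}\e(v_{m-2j}\theta),
\]
so that $|G_m(\theta)|\le1$. For $0<\rho\le1$, we introduce the set
\[
\cX_N=\cX_N(t,\rho)=\{a\in\Z/N\Z:\ |G_m(a/N)|\ge\rho\ \text{ for some }0\le m<t\}.
\]

\begin{lem}\label{lem:reflect}
If $\rho t\ge2$, then the number of $y\in\cS_N$ with $|F(y)|^2\ge3\rho$ is at
most $4t\lambda^{4/\rho}(\#\cX_N)^2$.
\end{lem}

\begin{proof}
Every solution of \eqref{eq:rec} satisfies
\begin{equation}\label{eq:two}
y_{i+h}+y_{i-h}=v_hy_i,\qquad y_{i+h}=u_hy_{i+1}-u_{h-1}y_i.
\end{equation}
Indeed, in each identity both sides obey \eqref{eq:rec} as functions of $h$,
and they agree for $h=0$ and $h=1$. The first identity gives
$y_{2j}+y_{2j'}=v_{j-j'}y_{j+j'}$. When $0\le j,j'<t$ and $j+j'=i$, the
difference $j-j'$ runs through $m_i,m_i-2,\dots,-m_i$, where
$m_i=\min\{i,2t-2-i\}<t$. Thus,
\[
F(y)^2=\frac1t\sum_{i=0}^{2t-2}G_{m_i}(y_i/N).
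\]

Suppose that $|F(y)|^2\ge3\rho$. The indices $i$ with $y_i\notin\cX_N$
contribute at most $2\rho$ in absolute value to the right side. So
$y_i\in\cX_N$ for at least $\rho t$ indices $i\in[0,2t-2]$. Two of these, say
$i$ and $i+h$, have
\[
1\le h\le\frac{2t-2}{\rho t-1}\le\frac4\rho.
\]
There are fewer than $2t$ possibilities for $i$ and at most $(\#\cX_N)^2$ for
the pair $(y_i,y_{i+h})$. Once these and $h$ are chosen, the second identity in
\eqref{eq:two} leaves at most $\gcd(u_h,N)\le\lambda^h$ values for $y_{i+1}$,
and then $y$ is determined. Finally,
$\sum_{1\le h\le4/\rho}\lambda^h\le2\lambda^{4/\rho}$ because $\lambda>2$.
\end{proof}

\begin{cor}\label{cor:M}
If $\rho t\ge2$, then for every positive integer $\ell$ we have
\[
M_N(n,t)^{2\ell}\le|Q(n)|\left(N(3\rho)^{\ell}
+4t\lambda^{4/\rho}\,\frac{(\#\cX_N)^2}{N}\right).
\]
\end{cor}

\begin{proof}
In Lemma~\ref{lem:trace}, use $|F(y)|\le1$ for the sequences counted by
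Lemma~\ref{lem:reflect}, and $|F(y)|^2<3\rho$ for the others.
\end{proof}

\section{The sets $\cX_N$ are small on average}
\label{sec:4}

We begin with a special case of the classical moment inequality for lacunary
sums (see Rudin \cite{Ru}). The standard proof is included, since the
dependence on the order of the moment matters to us.

\begin{lem}\label{lem:rudin}
For all integers $0\le m<t$ and $k\ge1$, we have
\[
\int_0^1|G_m(\theta)|^{2k}\,d\theta\le\left(\frac{25k}{t}\right)^k.
\]
\end{lem}

\begin{proof}
Let $J=\{1\le j\le m:j\equiv m\pmod2\}$ and
$W(\theta)=\sum_{j\in J}\e(v_j\theta)$. Then $\#J\le t/2$ and
$|tG_m-2W|\le1$. By \eqref{eq:size}, for $j\ge1$ we have
$|v_{j+1}|=|\tr A|\,|v_j|-|v_{j-1}|\ge2|v_j|$. Hence, no nonempty sum of terms
$\pm v_j$ with distinct $j\in J$ is zero.

Let $Y$ be either the real or the imaginary part of $W$, so that
$Y(\theta)=\sum_{j\in J}\cos(2\pi v_j\theta-\alpha)$ with $\alpha=0$ or
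$\pi/2$. By convexity, $e^{sc}\le\cosh s+c\sinh s$ for $s\in\R$ and
$-1\le c\le1$. Therefore,
\[
\int_0^1e^{sY}d\theta\le
\int_0^1\prod_{j\in J}\bigl(\cosh s+\cos(2\pi v_j\theta-\alpha)\sinh s\bigr)d\theta
=(\cosh s)^{\#J}\le e^{s^2t/4}.
\]
For $s>0$ we have $Y^{2k}\le(2k/(es))^{2k}(e^{sY}+e^{-sY})$. The choice
$s^2=4k/t$ yields $\int_0^1Y^{2k}d\theta\le2(kt/e)^k\le(kt)^k$. By Minkowski's
inequality, the $L^{2k}$ norm of $tG_m$ is at most $1+4\sqrt{kt}\le5\sqrt{kt}$.
\end{proof}

We now choose the parameters. Fix $0<\varepsilon\le1/10$, and let $K$, $t$ and
$\rho$ satisfy
\begin{equation}\label{eq:param}
3^{20/\varepsilon}\le K\le(\log x)^{\varepsilon},\qquad
t=\lceil K\log x\rceil,\qquad \rho=K^{-\varepsilon/4}.
\end{equation}
All estimates below are uniform in $K$. In the next proof we sum over the
modulus and count divisors. This is a familiar device for exponential
sequences (compare Garaev and Shparlinski \cite{GS}, and Eberhard and Varj\'u
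\cite{EV}), which we apply to a moment of order about $\log x/\log K$.

\begin{prop}\label{prop:sieve}
If $x$ is large and \eqref{eq:param} holds, then
\[
\sum_{N\le x}\#\cX_N(t,\rho)\le x^{1+3\varepsilon}.
\]
\end{prop}

\begin{proof}
Put $k=\lceil\log x/\log K\rceil\le2\log x/\log K$. Since $\log K\ge50$, we
have $25k/t\le1/K$, and so
\begin{equation}\label{eq:k}
\left(\frac{25k}t\right)^k\le\frac1x,\qquad
\rho^{-2k}=K^{\varepsilon k/2}\le x^{\varepsilon}.
\end{equation}
For a given $m$, write $|G_m(\theta)|^{2k}=\sum_{\xi\in\Z}c(\xi)\e(\xi\theta)$.
The coefficients $c(\xi)$ are nonnegative, and their sum is $G_m(0)^{2k}\le1$.
They vanish for $|\xi|>4k\lambda^t$ by \eqref{eq:size}. Moreover, $c(0)\le1/x$
by Lemma~\ref{lem:rudin} and \eqref{eq:k}.

Let $0<|\xi|\le4k\lambda^t$, and let $r$ be the number of distinct primes
dividing $\xi$. Then $r\ll t\ll(\log x)^{1+\varepsilon}$. By Rankin's trick,
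the number of divisors $N\le x$ of $\xi$ is at most
\[
\sum_{N\mid\xi}\left(\frac xN\right)^{\varepsilon}
\le x^{\varepsilon}\prod_{p\mid\xi}\left(1-p^{-\varepsilon}\right)^{-1}
\le x^{\varepsilon}\exp\Biggl(O\Biggl(\sum_{i=1}^{r}i^{-\varepsilon}\Biggr)\Biggr)
\le x^{\varepsilon+o(1)},
\]
because the last sum is $O(r^{1-\varepsilon})=O((\log x)^{1-\varepsilon^2})$.
It follows that
\[
\sum_{N\le x}\ \sum_{a=0}^{N-1}|G_m(a/N)|^{2k}
=\sum_{\xi}c(\xi)\sum_{\substack{N\le x\\ N\mid\xi}}N
\le x^2c(0)+x^{1+\varepsilon+o(1)}\le x^{1+\varepsilon+o(1)}.
\]
Each $a\in\cX_N$ contributes at least $\rho^{2k}$ to the left side for one of
the $t$ values of $m$. By \eqref{eq:k}, we conclude that
\[
\sum_{N\le x}\#\cX_N\le t\rho^{-2k}x^{1+\varepsilon+o(1)}
\le x^{1+2\varepsilon+o(1)},
\]
which is at most $x^{1+3\varepsilon}$ for large $x$.
\end{proof}

\section{An exceptional set of size at most $x^{1/2+o(1)}$}
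\label{sec:5}

We first combine the two preceding sections on a dyadic interval.

\begin{prop}\label{prop:dyadic}
Fix $0<\varepsilon\le1/10$. Let $x$ be large, and assume \eqref{eq:param}.
Then all but at most $x^{1/2+5\varepsilon}$ of the moduli $N\in(x/2,x]$
satisfy
\[
M_N(n,t)\le K^{-\varepsilon^2/11}\qquad
\text{for all }n\in\Z^2\text{ with }0<|n|\le x^{\varepsilon/2}.
\]
\end{prop}

\begin{proof}
We discard the moduli with $\#\cX_N>x^{1/2-2\varepsilon}$. By
Proposition~\ref{prop:sieve}, there are at most $x^{1/2+5\varepsilon}$ of
them. Let $N\in(x/2,x]$ be any other modulus. Since $\rho t\ge\log x\ge2$, we
may apply Corollary~\ref{cor:M}, and we do so with
\[
\ell=\left\lceil\frac{10\log x}{\varepsilon\log K}\right\rceil
\le\frac{11\log x}{\varepsilon\log K}.
\]
The lower bound on $K$ gives $3\rho\le K^{-\varepsilon/5}$, whence
$(3\rho)^\ell\le x^{-2}$. The upper bound on $K$ gives
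$1/\rho\le(\log x)^{\varepsilon^2/4}$, whence $4t\lambda^{4/\rho}=x^{o(1)}$.
Also, $|Q(n)|\ll x^{\varepsilon}$. Thus,
\[
M_N(n,t)^{2\ell}\ll x^{\varepsilon}\left(x^{-1}+x^{-4\varepsilon+o(1)}\right),
\]
so that $M_N(n,t)^{2\ell}\le x^{-2\varepsilon}$ for large $x$. Taking roots, we
get $M_N(n,t)\le x^{-\varepsilon/\ell}\le K^{-\varepsilon^2/11}$.
\end{proof}

\begin{thm}\label{thm:main}
Let $(w_N)$ be a sequence of nonnegative numbers with $w_N\log N\to0$. There is
a set $\cE$ of moduli with
\[
\#\cE(x)\le x^{1/2+o(1)}\qquad\text{as }x\to\infty,
\]
such that $\Delta_N(f,w_N)\to0$ for every $f\in C^\infty(\T^2)$ as
$N\to\infty$ outside $\cE$. In particular, $\cE$ is an exceptional set.
\end{thm}

\begin{proof}
For an integer $m\ge2$, call $N$ {\em $m$-good} if
$|\langle T_N(n)\psi,\psi\rangle|\le1/m$ for all $0<|n|\le m$ and all
$w_N$-quasimodes $\psi$. Fix $m$ for the moment, put $\varepsilon=1/(5m)$, and
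choose a constant $K\ge3^{20/\varepsilon}$ with
$K^{-\varepsilon^2/11}\le1/(2m)$. If $x$ is large, then
$K\le(\log x)^\varepsilon$ and $m\le x^{\varepsilon/2}$. Furthermore,
$2\lceil K\log x\rceil w_N\le1/(2m)$ for all $N\in(x/2,x]$. By
Proposition~\ref{prop:dyadic} and \eqref{eq:quasi}, there is an $x_m$ such
that, for $x\ge x_m$, at most $x^{1/2+1/m}$ moduli in $(x/2,x]$ fail to be
$m$-good.

We may suppose that $x_m$ increases to infinity. For each integer $r$ with
$2^r\ge x_2$, let $m(r)$ be the largest $m$ such that $x_m\le2^r$. We put into
$\cE$ those $N\in(2^{r-1},2^r]$ which are not $m(r)$-good. Since
$m(r)\to\infty$, we have
\[
\#\cE(x)\le\sum_{x_2\le2^r<2x}2^{r(1/2+1/m(r))}\le x^{1/2+o(1)}.
\]
If $N\in(2^{r-1},2^r]$ is not in $\cE$, then
\[
\Delta_N(f,w_N)\le\frac1{m(r)}\sum_{n\in\Z^2}|\widehat f(n)|
+\sum_{|n|>m(r)}|\widehat f(n)|,
\]
and the right side tends to zero as $r\to\infty$.
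\end{proof}

\begin{rem}
The proof uses \eqref{eq:weyl} and \eqref{eq:egorov} only up to factors of
absolute value one. It therefore also covers the quantizations with twisted
boundary conditions in \cite{BD,FND}, which require no parity assumption on
$A$. The exponent $1/2$ cannot be lowered by improving
Proposition~\ref{prop:sieve}: the sum there is at least $\lfloor x\rfloor$,
because $0\in\cX_N$ for every $N$.
\end{rem}

Outside a slightly larger set we also obtain a rate of convergence. It is much
slower than the power of $N$ found in \cite{Bo}, but it holds with far fewer
exceptions.

\begin{cor}\label{cor:rate}
Fix $0<\delta<1/2$. There is a set $\cE_\delta$ with
$\#\cE_\delta(x)\ll x^{1/2+\delta}$ such that, for every fixed
$f\in C^\infty(\T^2)$,
\[
\Delta_N(f)\ll(\log N)^{-\delta^3/1375}\qquad\text{for }N\notin\cE_\delta,\ N\ge2.
\]
\end{cor}

\begin{proof}
Use Proposition~\ref{prop:dyadic} with $\varepsilon=\delta/5$ and
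$K=(\log x)^\varepsilon$, where $x$ runs over the large powers of $2$, and let
$\cE_\delta$ consist of the discarded moduli. For every other large $N$,
inequality \eqref{eq:quasi} with $w=0$ gives
\[
\Delta_N(f)\le(\log N)^{-\varepsilon^3/11}\sum_{n\in\Z^2}|\widehat f(n)|
+\sum_{|n|>N^{\varepsilon/2}}|\widehat f(n)|.
\]
The last sum is $O(1/N)$, since $f$ is smooth.
\end{proof}

\begin{cor}
Fix $\delta>0$ and $u>2$. As $x\to\infty$, the set $\cE$ of
Theorem~\ref{thm:main} contains a vanishing proportion of
\begin{enumerate}
\item[$(a)$] the integers in $[x,x+x^{1/2+\delta}]$,
\item[$(b)$] the integers $N\le x$ with no prime factor exceeding $(\log x)^u$.
\end{enumerate}
\end{cor}

\begin{proof}
Part $(a)$ is immediate. The number of integers in $(b)$ is $x^{1-1/u+o(1)}$
(see \cite[Chapter III.5]{Te}), and $1-1/u>1/2$.
\end{proof}

\section{Moduli in polynomial sequences}
\label{sec:6}

The squares are just too sparse for Theorem~\ref{thm:main} to say anything
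about them. They can be reached by making use of the phases in
\eqref{eq:weyl}, which Lemma~\ref{lem:trace} ignores. The next inequality is in
the spirit of the Lov\'asz theta bound for anticommuting observables (see
Hastings and O'Donnell \cite{HO}).

\begin{lem}\label{lem:comm}
Let $V_1,\dots,V_R$ be unitary operators with $V_iV_j=E_{ij}V_jV_i$ for some
scalars $E_{ij}$, and let $\|E\|$ be the operator norm of the matrix
$E=(E_{ij})$. If $\psi$ is a unit vector with $\langle V_i\psi,\psi\rangle=c$
for all $i$, then $|c|^2\le\|E\|/R$.
\end{lem}

\begin{proof}
We have $V_j^*V_i=E_{ij}V_iV_j^*$, and so
\[
R^2|c|^2\le\Bigl\|\sum_iV_i\psi\Bigr\|^2
=\sum_{i,j}E_{ij}\langle V_j^*\psi,V_i^*\psi\rangle
\le\|E\|\sum_i\|V_i^*\psi\|^2=R\|E\|.
\]
The second inequality is seen by expanding the vectors $V_i^*\psi$ in an
orthonormal basis.
\end{proof}

We also need van der Corput's estimate \cite[Theorems 5.9, 5.11 and 5.13]{Ti}.
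If $k\ge2$ is fixed and $\phi$ is a smooth real function with
$|\phi^{(k)}|\asymp\Lambda$ on $[x/2,x]$, then
\begin{equation}\label{eq:vdc}
\sum_{x/2<m\le x}\e(\phi(m))\ll x\Lambda^{1/(2^k-2)}+x^{1-2^{2-k}}\Lambda^{-1/(2^k-2)}.
\end{equation}
The right side is $o(x)$ when $x^{-3/2}\le\Lambda\le x^{-1/2}$.

\begin{thm}
Let $P\in\Z[X]$ be a fixed polynomial of degree $d\ge1$ with positive leading
coefficient. For every $f\in C^\infty(\T^2)$, we have
\[
\sum_{x/2<m\le x}\Delta_{P(m)}(f)=o(x)\qquad\text{as }x\to\infty.
\]
\end{thm}

\begin{proof}
Fix a nonzero $n\in\Z^2$ and a positive integer $R$. Let $c_N(n)$ be the
maximum of $|\langle T_N(n)\psi,\psi\rangle|$ over the normalized
eigenfunctions $\psi$ of $U_N$. Put $s=\lceil(d+2)\log x/\log\lambda\rceil$,
and for $1\le i\le R$ let $t_i=2^is$ and $V_i=T_N(nA^{t_i})$. By
\eqref{eq:egorov}, each $V_i$ has the same expectation as $T_N(n)$ in an
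eigenfunction. By \eqref{eq:weyl} and \eqref{eq:power}, these operators satisfy
the hypothesis of Lemma~\ref{lem:comm} with $E_{ij}=\e(Q(n)u_{t_j-t_i}/N)$.
Since $\|E\|^4\le\tr((EE^*)^2)$, we obtain
\begin{equation}\label{eq:eight}
c_N(n)^8\le\frac1{R^4}\sum_{i,i',j,j'=1}^{R}\e\left(\frac{\xi(i,i',j,j')}{N}\right),
\end{equation}
where
\[
\xi(i,i',j,j')=Q(n)\left(u_{t_j-t_i}-u_{t_j-t_{i'}}+u_{t_{j'}-t_{i'}}-u_{t_{j'}-t_i}\right).
\]

At most $6R^3$ of the quadruples have a repeated entry. For any other
quadruple, the absolute values of the four subscripts of $u$ are distinct
positive multiples of $s$, none exceeding $2^Rs$. By \eqref{eq:size}, the term
with the largest one dominates. So, for large $x$, we have $|\xi|=x^{d+\beta}$
with $1\le\beta\ll1$. Let $k=\lceil\beta+1/2\rceil$, which is at least $2$ and
bounded. The function $\phi=\xi/P$ satisfies $|\phi^{(k)}|\asymp x^{\beta-k}$
on $[x/2,x]$, and $-3/2<\beta-k\le-1/2$. Hence, \eqref{eq:vdc} shows that the
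sum of $\e(\xi/P(m))$ over $x/2<m\le x$ is $o(x)$.

Summing \eqref{eq:eight} over $N=P(m)$, we arrive at
\[
\sum_{x/2<m\le x}c_{P(m)}(n)^8\le\frac{6x}{R}+o(x).
\]
As $R$ is arbitrary, H\"older's inequality shows that the mean of $c_{P(m)}(n)$
over $x/2<m\le x$ tends to zero for each $n\ne0$. Since $c_N(n)\le1$ and
$\Delta_N(f)\le\sum_{n\ne0}|\widehat f(n)|\,c_N(n)$, the theorem follows by
dominated convergence.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} S. Bhakta and I. E. Shparlinski, On the equidistribution of
eigenfunctions of higher dimensional cat maps modulo prime powers, preprint,
arXiv:2611.13720.

\bibitem{Bo} J. Bourgain, A remark on quantum ergodicity for CAT maps, in
{\em Geometric Aspects of Functional Analysis}, Lecture Notes in Math.
{\bf 1910}, Springer, Berlin, 2007, 89--98.

\bibitem{BD} A. Bouzouina and S. De Bi\`evre, Equipartition of the
eigenfunctions of quantized ergodic maps on the torus, {\em Comm. Math. Phys.}
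{\bf 178} (1996), 83--105.

\bibitem{Ca} R. D. Carmichael, On the numerical factors of the arithmetic forms
$\alpha^n\pm\beta^n$, {\em Ann. of Math.} {\bf 15} (1913), 30--70.

\bibitem{DGI} M. Degli Esposti, S. Graffi and S. Isola, Classical limit of the
quantized hyperbolic toral automorphisms, {\em Comm. Math. Phys.} {\bf 167}
(1995), 471--507.

\bibitem{EV} S. Eberhard and P. P. Varj\'u, Mixing time of the
Chung--Diaconis--Graham random process, {\em Probab. Theory Related Fields}
{\bf 179} (2021), 317--344.

\bibitem{Er} P. Erd\H os, On pseudoprimes and Carmichael numbers,
{\em Publ. Math. Debrecen} {\bf 4} (1956), 201--206.

\bibitem{FND} F. Faure, S. Nonnenmacher and S. De Bi\`evre, Scarred eigenstates
for quantum cat maps of minimal periods, {\em Comm. Math. Phys.} {\bf 239}
(2003), 449--492.

\bibitem{GS} M. Z. Garaev and I. E. Shparlinski, The large sieve inequality
with exponential functions and the distribution of Mersenne numbers modulo
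primes, {\em Int. Math. Res. Not.} (2005), no.~39, 2391--2408.

\bibitem{HB} J. H. Hannay and M. V. Berry, Quantization of linear maps on a
torus -- Fresnel diffraction by a periodic grating, {\em Phys. D} {\bf 1}
(1980), 267--290.

\bibitem{HO} M. B. Hastings and R. O'Donnell, Optimizing strongly interacting
fermionic Hamiltonians, in {\em Proc. 54th ACM Symposium on Theory of
Computing}, 2022, 776--789.

\bibitem{KORS} P. Kurlberg, A. Ostafe, Z. Rudnick and I. E. Shparlinski, On
quantum ergodicity for higher dimensional cat maps, arXiv:2411.05997.

\bibitem{KR1} P. Kurlberg and Z. Rudnick, Hecke theory and equidistribution for
the quantization of linear maps of the torus, {\em Duke Math. J.} {\bf 103}
(2000), 47--77.

\bibitem{KR2} P. Kurlberg and Z. Rudnick, On quantum ergodicity for linear maps
of the torus, {\em Comm. Math. Phys.} {\bf 222} (2001), 201--227.

\bibitem{OSV} A. Ostafe, I. E. Shparlinski and J. F. Voloch, Equations and
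character sums with matrix powers, Kloosterman sums over small subgroups, and
quantum ergodicity, {\em Int. Math. Res. Not.} (2023), no.~16, 14196--14238.

\bibitem{Ru} W. Rudin, Trigonometric series with gaps, {\em J. Math. Mech.}
{\bf 9} (1960), 203--227.

\bibitem{Te} G. Tenenbaum, {\em Introduction to Analytic and Probabilistic
Number Theory}, Cambridge University Press, 1995.

\bibitem{Ti} E. C. Titchmarsh, {\em The Theory of the Riemann Zeta-Function},
2nd ed., revised by D. R. Heath-Brown, Oxford University Press, 1986.

\end{thebibliography}

\end{document}
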